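\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cl}{\overline}

\title{Uniqueness and Stability for the Maximum Number of Relevant Variables
in a Bounded Degree Boolean Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Boolean function of real degree at most $d$ has at most $3\cdot 2^{d-1}-2$ relevant
variables, and that exactly one function attains this bound, up to renaming and negating variables.
The best published bound is Wellens's $4.394\cdot 2^d$, which improved the $6.614\cdot 2^d$ of Chiarelli,
Hatami and Saks. A Lean-verified proof of the value $3\cdot 2^{d-1}-2$ was recently announced; our proof
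does not rely on it.

We also prove a stability theorem. If the number of relevant variables is $(3/2-\varepsilon)2^d$, then all
but $(4\varepsilon+o(1))2^d$ of them matter only when $d-O(\log d)$ independent conditions of the form
$x_s=\pm1$ or $x_s=\pm x_t$ hold.
\end{abstract}

\section{Introduction}

Write a Boolean function $f:\{-1,1\}^n\to\{-1,1\}$ as $\sum_S \hat f(S)\chi_S$, where
$\chi_S=\prod_{i\in S}x_i$. We call $S$ a \emph{monomial} of $f$ if $\hat f(S)\ne0$. The \emph{degree} of
$f$ is the largest size of a monomial, and a variable is \emph{relevant} if some monomial contains it.
The derivative $D_if=\frac12(f|_{x_i=1}-f|_{x_i=-1})$ takes values in $\{0,\pm1\}$, and the
\emph{influence} of $i$ is $p_i=\Pr[D_if\ne0]=\sum_{S\ni i}\hat f(S)^2$. We write $R(f)$ for the number of
relevant variables, and $R_d$ for its maximum over Boolean functions of degree at most $d$.

Nisan and Szegedy~\cite{NS} showed that $R_d\le d2^{d-1}$. Chiarelli, Hatami and Saks~\cite{CHS} found the
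order of growth by proving $R_d\le6.614\cdot2^d$, and Wellens~\cite{W} lowered the constant to $4.394$.
In the other direction, let $\Xi_1(x)=x$ and
\[
\Xi_d(s,t,\vec x,\vec y)=\frac{s+t}{2}\,\Xi_{d-1}(\vec x)+\frac{s-t}{2}\,\Xi_{d-1}(\vec y).
\]
This is a Boolean function of degree $d$ with $3\cdot2^{d-1}-2$ relevant variables. The construction goes
back to Carlet and Tarannikov and was rediscovered in~\cite{CHS}. Filmus and
Ihringer~\cite[Section 1.1]{FI} give its history, including the proofs that it is optimal for $d\le3$.
The functions of degree $3$ were classified by Rasoolzadeh~\cite{R}.

Our main result is:

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $f$ be a Boolean function of degree at most $d$. Then $R(f)\le3\cdot2^{d-1}-2$.
Equality holds if and only if $f$, as a function of its relevant variables, is obtained from $\Xi_d$ by
renaming and negating variables.
\end{theorem}

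Filmus and Ihringer also report a recent announcement of a Lean-verified proof that
$R_d=3\cdot2^{d-1}-2$ for all $d$ (reference~4 of~\cite{FI}), so we claim no priority for this value.
We know that work only through their report, which mentions the value alone. What we add is the uniqueness
in Theorem~\ref{thm:main} and the next two theorems, each of which also refines the bound.

By a \emph{hyperplane} we mean a subset of the cube of the form $\{x_s=a\}$ or $\{x_s=ax_t\}$, with
$a=\pm1$ and $s\neq t$. A hyperplane not involving $x_i$ is a \emph{switch} for the relevant variable $i$
if $D_if$ vanishes on it. Switches are \emph{independent} if they are independent events. A variable with
$r$ independent switches has influence at most $2^{-r}$.

\begin{theorem}\label{thm:stab}
Let $f$ be a Boolean function of degree at most $d$, and let $1\le r<d$. All but at most
\[
4\bigl(3\cdot2^{d-1}-2-R(f)\bigr)+10\,d^3\,2^r
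\]
of the relevant variables of $f$ have $r$ independent switches. In particular, if no variable has $r$
independent switches, then $R(f)\le\frac65\cdot2^d+d^32^{r+1}$.
\end{theorem}

Taking $r=d-\lceil4\log_2d\rceil$ gives the statement in the abstract. The error term is optimal up to a
factor $O(d^3)$, since $2^r-2$ variables of $\Xi_d$ have influence greater than $2^{-r}$.

The proofs in~\cite{CHS,W} bound $\sum_i2^{-\deg_i(f)}$, where $\deg_i(f)$ is the largest size of a
monomial containing $i$. For this sum we obtain the following inequality, which is tight for every $\Xi_d$.

\begin{theorem}\label{thm:weighted}
For every nonconstant Boolean function $f$, with $i$ ranging over the relevant variables,
\[
\sum_i2^{-\deg_i(f)}+2\max_i2^{-\deg_i(f)}\le\frac32 .
\]
\end{theorem}

The plan is to remove the switches of an extremal function one at a time, leaving a label as a record of
each. A \emph{labelled function} $F$ of order $d$ consists of a nonconstant Boolean function $f$, a finite
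set of \emph{labels}, and a set $L_e$ of labels for each \emph{element} $e$. Here the elements are the
labels and the relevant variables; irrelevant variables are ignored from now on. For a set $S$ of variables
put $L(S)=\bigcup_{i\in S}L_i$ and $\cl S=S\cup L(S)$. The \emph{carriers} of $e$ are the variables $i$
with $e\in\{i\}\cup L_i$. We require:
\begin{itemize}
\item[(L1)] $\lambda\in L_\lambda$ for each label $\lambda$, distinct labels have distinct sets, and
$\lambda\in L_e$ implies $L_\lambda\subseteq L_e$;
\item[(L2)] every label has a carrier;
\item[(L3)] $|\cl S|\le d$ for every monomial $S$ of $f$.
\end{itemize}
Define weights by
\[
w(e)=2^{|L_e|-d},\qquad W(F)=2^{1-d}+\sum_ew(e),
\]
and extend $w$ additively to sets of elements. By the bound of Nisan and Szegedy, $W$ takes finitely many
values for each order $d$. Let $W_d$ be the largest, and call $F$ \emph{extremal} if $W(F)=W_d$.

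If the labels $\lambda\in L_e$ are listed by nondecreasing $|L_\lambda|$, then by (L1) the $m$th has
$|L_\lambda|\le m$. Summing a geometric series gives
\begin{equation}\label{eq:chain}
w(P)\le2w(e)\bigl(1-2^{-|P|}\bigr)\ \text{ for }P\subseteq L_e,
\qquad\text{and so}\qquad 2^{1-d}+w(L_e)\le2w(e).
\end{equation}

The \emph{trees} are the following labelled functions. A tree of order $1$ is $\pm x_i$ with no labels.
A tree of order $d>1$ is formed in one of two ways.
\begin{itemize}
\item Take a tree of order $d-1$ and a new label $\lambda$ with $L_\lambda=\{\lambda\}$, and add $\lambda$
to every $L_e$.
\item Take trees $A,B$ of order $d-1$ with no common element, and new variables $s,t$ with
$L_s=L_t=\emptyset$, and form $\frac{x_s+x_t}2A+\frac{x_s-x_t}2B$.
\end{itemize}
We picture a rooted tree with all leaves at depth $d-1$. Its unary nodes are labels, its binary nodes are
pairs of variables, its leaves are variables, and $L_e$ is the set of labels on the path from the root to
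$e$. By induction, a tree has $W=3/2$ and satisfies $|\cl S|=d$ for all monomials $S$. Hence $W_d\ge3/2$.

We need two lemmas, proved in Sections~\ref{sec:switch} and~\ref{sec:noswitch}.

\begin{lemma}\label{lem:switch}
Let $F$ be extremal, and suppose that every extremal labelled function of the same order with fewer
variables is a tree. If some variable of $F$ has a switch, then $F$ is a tree.
\end{lemma}

\begin{lemma}\label{lem:noswitch}
If $F$ is extremal and has at least two variables, then some variable has a switch.
\end{lemma}

If $F$ has a single variable $i$, then $W(F)\le3w(i)\le3/2$ by~\eqref{eq:chain}. Equality requires $d-1$
labels with nested sets, in which case $F$ is a tree. So the two lemmas show, by induction on the number of
variables, that
\begin{equation}\label{eq:key}
\text{every extremal labelled function is a tree, and }W_d=3/2.
\end{equation}

With no labels we have $W=(R(f)+2)2^{-d}$, and a tree with no labels is $\Xi_d$ up to renaming and negating
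variables. This proves Theorem~\ref{thm:main}. For Theorem~\ref{thm:weighted}, let $d=\deg(f)$ and use
labels $\lambda_1,\dots,\lambda_{d-\min_i\deg_i(f)}$, with $L_{\lambda_m}=\{\lambda_1,\dots,\lambda_m\}$ and
$L_i=\{\lambda_1,\dots,\lambda_{d-\deg_i(f)}\}$. Then (L1)--(L3) hold, and $W$ is the left side of the
inequality.

The weights, and their behaviour under random restrictions, extend those of~\cite{CHS}. Comparing weight
with influence is the method of~\cite{NS}. The saving from restrictions that kill all remaining variables
(Claim~\ref{cl:local}) has a counterpart in Wellens's argument for certificate complexity~\cite{W}.
The removal of switches is in the spirit of Zykov's symmetrization of graphs.

\section{Proof of Lemma~\ref{lem:switch}}\label{sec:switch}

A label is \emph{private} to a variable $t$ if $t$ is its only carrier. Let $u(t)$ be $w(t)$ plus the
weight of the labels private to $t$.

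We first describe how to \emph{split} an arbitrary labelled function $F$ at a variable $t$. For $b=\pm1$
let $f_b=f|_{x_t=b}$, and let $X_b$ be the set of variables relevant to $f_b$ but not to $f_{-b}$. Let
$Y_b$ consist of $X_b$ and the labels outside $L_t$ whose carriers all lie in $X_b$. If $X_b\ne\emptyset$,
define $F_b$ on the function $f_b$ as follows. Delete $t$ and $Y_{-b}$, create a label $\lambda^*$ with
$L_{\lambda^*}=L_t\cup\{\lambda^*\}$, and replace $L_e$ by $L_e\cup L_t\cup\{\lambda^*\}$ for each
$e\in Y_b$.

If $L_e$ contains a label of $Y_b$, then $e\in Y_b$, and likewise for $Y_{-b}$. It follows that $F_b$
satisfies (L1) and (L2). Let $T$ be a monomial of $f_b$. If $T$ misses $X_b$, then $\cl T$ is unchanged.
If $T$ meets $X_b$, then it is not a monomial of $f_{-b}$, so $T\cup\{t\}$ is a monomial of $f$, and
\begin{equation}\label{eq:size}
\text{the size of $\cl T$ in $F_b$ equals the size of $\cl{T\cup\{t\}}$ in $F$.}
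\end{equation}
Thus (L3) holds too.

\begin{claim}\label{cl:split}
If $X_b\neq\emptyset=X_{-b}$, then $W(F_b)>W(F)+u(t)$. If both sets are nonempty, then
\[
\tfrac12\bigl(W(F_1)+W(F_{-1})\bigr)\ge W(F)+u(t),
\]
and equality implies one of the following:
\begin{itemize}
\item[(i)] $t$ has no private label, and $L_t\subseteq L_e$ for all $e\in Y_1\cup Y_{-1}$;
\item[(ii)] each of $X_1,X_{-1}$ is a single variable of weight at most $w(t)/2$.
\end{itemize}
\end{claim}

\begin{proof}
The label $\lambda^*$ has weight $2w(t)$, so
\[
W(F_b)=W(F)+w(t)+w(Y_b)-w(Y_{-b})+\delta_b,\qquad
\delta_b=2^{1-d}\sum_{e\in Y_b}\bigl(2^{|L_e\cup L_t|}-2^{|L_e|}\bigr).
\]
Each $i\in X_b$ contributes at least $2w(t)(1-2^{-|L_t\setminus L_i|})$ to $\delta_b$. The labels private
to $t$ lie in $L_t\setminus L_i$, so by~\eqref{eq:chain} this is at least $u(t)-w(t)$. Both inequalities
follow. Equality means that $\delta_1=\delta_{-1}=u(t)-w(t)$. If this number is zero, we get (i). If it is
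positive, each $X_b$ is a single variable $i$ with $L_i\subsetneq L_t$, and we get (ii).
\end{proof}

Now let $F$ be as in Lemma~\ref{lem:switch}. By Claim~\ref{cl:split} and extremality, no switch involves
just one variable. Choose a switch $\{x_s=\pm x_t\}$ with $w(s)+w(t)$ minimal, named so that
$u(s)\le u(t)$.

For $a=\pm1$, obtain $F^a$ by setting $x_s=a$ and deleting $s$ and its private labels. All other variables
stay relevant, so $F^a$ is a labelled function with $W(F^a)=W(F)-u(s)$, and $u(t)$ has not decreased.
Split $F^a$ at $t$, with sets $X^a_b,Y^a_b$. Because of the chosen switch, at least one $X^a_b$ is
nonempty. Claim~\ref{cl:split} and extremality now show that both are nonempty, that equality holds in the
claim, and that $u(s)=u(t)$. Moreover all four $F^a_b$ are extremal, and hence are trees. Since
$u(s)=u(t)$, all of this also holds with $s$ and $t$ exchanged.

\medskip\noindent\emph{The function.}
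Write $f=\sum_Th_T(x_s,x_t)\chi_T$, where $T$ avoids $s$ and $t$. If $h_T$ is a nonzero constant, then $T$
meets no $X^a_b$. Suppose $h_T$ is nonconstant, so that $|\cl T|<d$ in $F$. If $h_T(a,b)\ne0$, then
$|\cl T|=d$ in the tree $F^a_b$, so $T$ meets $X^a_b$. Therefore $h_T(a,-b)=0$, and by~\eqref{eq:size} and
(L3), $T\cup\{s,t\}$ is not a monomial of $f$. So $h_T$ is affine and has a zero for each value of $x_s$.
By symmetry it has a zero for each value of $x_t$. This makes it a multiple of $x_s+x_t$ or of $x_s-x_t$.
Hence
\[
f=G+\frac{x_s+x_t}2P_1+\frac{x_s-x_t}2P_{-1},
\]
where $G+P_b$ is the function of $F^1_b$, and $P_b$ is the sum of its terms that meet $X^1_b$.

In the tree $F^1_b$, the elements below $\lambda^*$ are those of $Y^1_b$. Thus $P_b=c_bA_b$, where $A_b$ is
the function of the subtree below $\lambda^*$, and $c_b$ is the product of the factors
$(x_{s'}\pm x_{t'})/2$ at the binary nodes above $\lambda^*$. Since $G+c_bA_b$ is Boolean for either value
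of $A_b$, we have $c_b^2=1-G^2$. So $c_1$ and $c_{-1}$ have the same support. Being products over disjoint
pairs, they agree up to sign. After negating $A_{-1}$ if necessary,
\begin{equation}\label{eq:form}
f=G+c_1\Bigl(\frac{x_s+x_t}2A_1+\frac{x_s-x_t}2A_{-1}\Bigr).
\end{equation}

\noindent\emph{The labels.}
Suppose (ii) holds for $F^1$. Then $A_1=\pm x_i$ and $A_{-1}=\pm x_j$ with $w(i)+w(j)\le w(t)$.
By~\eqref{eq:form}, $\{A_1=-A_{-1}\}$ is a switch for $s$, contradicting the minimality of $w(s)+w(t)$.
So (i) holds. It also holds with $s$ and $t$ exchanged, and by~\eqref{eq:form} the exchange does not alter
the sets $X^1_b$. Consequently neither $s$ nor $t$ has a private label, $|L_s|=|L_t|$, and
$L_s\subseteq L_i$ for all $i\in X^1_1\cup X^1_{-1}$.

A label of $L_s$ has a carrier in $X^1_{-1}$, so it is not below $\lambda^*$ in $F^1_1$. It does lie on the
path to a variable below $\lambda^*$. So it is above $\lambda^*$, that is, in $L_t$. Hence $L_s=L_t$.

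Take the tree $F^1_1$, replace the unary node $\lambda^*$ by the binary node $(s,t)$, and give this node as
its second subtree the subtree below $\lambda^*$ in $F^1_{-1}$, negated if necessary. The depths match,
since $\lambda^*$ has depth $|L_t|+\deg c_1$ in both trees. By~\eqref{eq:form}, (i) and $L_s=L_t$, the
resulting tree is $F$. \qed

\section{Bounds for random restrictions}\label{sec:restrict}

We use two standard facts.

\begin{fact}\label{fact:supp}
If $M$ is an inclusion-maximal monomial of a real function $h$ on the cube, then
$\Pr[h\ne0]\ge2^{-|M|}$.
\end{fact}

Indeed, $M$ remains a monomial however the other variables are set.

\begin{fact}\label{fact:lo}
If $\ell$ is a nonconstant affine function on the cube, then either $\Pr[\ell\ne0]\ge5/8$ or $\{\ell=0\}$
is a hyperplane.
\end{fact}

To see this, let $\ell$ have $m$ nonzero coefficients, counting the constant term. Multiplying that term by
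a random sign does not change $\Pr[\ell=0]$. Erd\H{o}s's form of the Littlewood--Offord lemma~\cite{E} then
gives $\Pr[\ell=0]\le\binom m{\lfloor m/2\rfloor}2^{-m}$, which is at most $3/8$ for $m\ge3$. For $m\le2$
the zero set is empty or a hyperplane.

Let $F$ be a labelled function of order $d$, let $H$ be a set of variables, and let $f_\alpha$ be the
restriction of $f$ by $\alpha\in\{-1,1\}^H$. An element $e$ \emph{survives} if $e\in\cl T$ for some
monomial $T$ of $f_\alpha$. Its \emph{slack} $\sigma_e$ is then the minimum of $d-|\cl T|$ over these $T$.
Its \emph{gain} $\gamma_e(\alpha)$ is $2^{\sigma_e}$ if it survives, and $0$ otherwise.

\begin{proposition}\label{prop:upper}
For every $\alpha$, we have $\sum_ew(e)\gamma_e(\alpha)\le W_d-2^{1-d}$.
\end{proposition}

\begin{proof}
We may assume $f_\alpha$ is nonconstant. Keep the surviving elements. Create new labels
$\nu_1,\dots,\nu_{\max_e\sigma_e}$ with $L_{\nu_m}=\{\nu_1,\dots,\nu_m\}$, and add
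$\nu_1,\dots,\nu_{\sigma_e}$ to each surviving $L_e$. Since $\lambda\in L_e$ implies
$\sigma_\lambda\le\sigma_e$, conditions (L1) and (L2) hold. For a monomial $T$, the set $\cl T$ grows by
$\max_{i\in T}\sigma_i\le d-|\cl T|$, so (L3) holds. In the new labelled function, $e$ has weight
$w(e)\gamma_e(\alpha)$.
\end{proof}

\begin{proposition}\label{prop:gain}
Let $e$ be an element with no carrier in $H$, let $i$ be a carrier of $e$, and let $r\ge1$. Suppose that
$|\cl{S\setminus H}|\le d-r$ for every monomial $S$ of $f$ with $e\in\cl S$. Then for uniform $\alpha$ we
have $\E\gamma_e\ge1$. Moreover $\E\gamma_e\ge5/4$ unless $i$ has $r$ independent switches.
\end{proposition}

\begin{proof}
Write $f_\alpha=\sum_Th_T(\alpha)\chi_T$. By (L3), $\deg h_T\le d-|\cl T|$. Among the $T$ with
$e\in\cl T$ and $h_T\not\equiv0$, choose one with $|\cl T|$ largest. Put $h=h_T$ and
$\sigma=d-|\cl T|\ge r$. Whenever $h(\alpha)\ne0$ we have $\gamma_e(\alpha)=2^\sigma$. So
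Fact~\ref{fact:supp} gives $\E\gamma_e\ge2^{\sigma-\deg h}\ge1$.

Let $\Pi$ be a hyperplane in the variables of $H$ that is not a switch for $i$. Then some $h_{T'}$ with
$i\in T'$ is not identically zero on $\Pi$. Restricting to $\Pi$ eliminates a variable without raising
degrees. The argument above, applied to the coefficients that do not vanish identically on $\Pi$,
therefore gives
\begin{equation}\label{eq:cond}
\E[\gamma_e\mid\Pi]\ge1.
\end{equation}

Suppose now that $\E\gamma_e<5/4$. Then $\deg h=\sigma$, so $h$ has a monomial $M$ of size $\sigma$. For
$t\in M$, view $h$ as a polynomial in the variables of $M\setminus\{t\}$, and let $\ell_t$ be its
coefficient of $\chi_{M\setminus\{t\}}$. This is an affine function of the other variables, and it depends
on $x_t$. For each setting of those variables with $\ell_t\ne0$, we have $h\ne0$ with probability at least
$2^{1-\sigma}$. So the event $\ell_t\ne0$ contributes at least $2\Pr[\ell_t\ne0]$ to $\E\gamma_e$.

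By Fact~\ref{fact:lo}, $\{\ell_t=0\}$ must be a hyperplane. It is a switch for $i$, since
otherwise~\eqref{eq:cond} would give $\E\gamma_e\ge1+\frac12$. These $\sigma$ switches are independent,
because $x_t$ occurs in $\ell_t$ and in no other $\ell_{t'}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:noswitch}}\label{sec:noswitch}

Suppose that $F$ is extremal, has at least two variables, and has no switch. We show that $W(F)<3/2$,
which contradicts $W_d\ge3/2$. We first bound the influences from below, and then spread $W(F)$ over the
monomials using Parseval's identity.

The \emph{level} of a variable $j$ is $k=d-|L_j|$. Thus $w(j)=2^{-k}$ and $\deg D_jf\le k-1$. Every level
is at least $2$, since level $1$ forces $f=\pm x_j$. For a nonempty set $Q$ of variables, define
\[
\mu(Q)=\sum_{S\cap Q\ne\emptyset}\hat f(S)^2,\qquad N(Q)=\bigcup_{S\cap Q\ne\emptyset}\cl S,
\]
where $S$ ranges over monomials.

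\begin{claim}\label{cl:local}
$2^{1-d}+w(N(Q))\ge\frac3{10}+\frac65\mu(Q)$.
\end{claim}

\begin{proof}
Let $H$ be the set of variables in $N(Q)\setminus Q$, and let $Z$ be the set of elements outside $N(Q)$.
For $\alpha\in\{-1,1\}^H$ write $f_\alpha=\varphi_\alpha+\psi_\alpha$, where $\varphi_\alpha$ is the sum of
the terms meeting $Q$. The two parts involve disjoint sets of variables and their sum is Boolean, so one of
them is constant. Hence no element of $Z$ survives when $\varphi_\alpha\not\equiv0$. This event has
probability at least $\E_\alpha\|\varphi_\alpha\|_2^2=\mu(Q)>0$.

Let $e\in Z$. No carrier of $e$ lies in $N(Q)$. If a monomial $S$ with $e\in\cl S$ had
$|\cl{S\setminus H}|=d$, it would avoid $H$ and be inclusion-maximal, and $e$ would always survive.
So Proposition~\ref{prop:gain} applies with $r=1$ and gives $\E\gamma_e\ge5/4$. By
Proposition~\ref{prop:upper}, $\frac54w(Z)\le(1-\mu(Q))W_d$. Therefore
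\[
2^{1-d}+w(N(Q))=W_d-w(Z)\ge\tfrac15\bigl(1+4\mu(Q)\bigr)W_d,
\]
and $W_d\ge3/2$.
\end{proof}

Suppose distinct variables $i,j$ lie in a common monomial. Then $D_iD_jf$ is nonzero, takes values in
$\frac12\mathbb Z$, and has degree at most $d-|L_i\cup L_j|-2$. By Fact~\ref{fact:supp},
$\sum_{S\ni i,j}\hat f(S)^2\ge2^{|L_i\cup L_j|-d}$. So if $i$ is a carrier of $e$, then
\begin{equation}\label{eq:nbr}
\sum_{S:\ j\in S,\ e\in\cl S}\hat f(S)^2\ \ge\
\begin{cases}w(e)&\text{always,}\\ 2w(e)&\text{if }L_j\not\subseteq L_i.\end{cases}
\end{equation}

We also need the following part of a theorem of Kasami and Tokura~\cite{KT}.

\begin{fact}\label{fact:kt}
Suppose a polynomial of degree at most $r$ over $\mathbb F_2$ is nonzero on a fraction $p$ of its inputs,
where $0<p<2^{1-r}$. Then $p=(2-2^{1-m})2^{-r}$ for an integer $m\ge1$. If $m=2$, the polynomial is
affinely equivalent to $y_1\cdots y_{r-2}(y_{r-1}y_r+y_{r+1}y_{r+2})$.
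\end{fact}

For $j$ of level $k$, this applies with $r=k-1$ to the indicator of $D_jf\ne0$. Indeed, in $0/1$ variables
$D_jf$ has integer coefficients, and the indicator is its reduction modulo $2$.

Put $\theta_j=w(j)/p_j$, and define the nonincreasing sequence
\[
a_2=a_3=a_4=\frac13,\qquad a_5=\frac27,\qquad a_k=\frac{k-11/5}{\frac3{10}2^k-3}\quad(k\ge6).
\]
Here $a_6=19/81$, and $ka_k\le56/59$ for $k\ge7$.

\begin{claim}\label{cl:theta}
Let $j$ have level $k$. Then $\theta_j\le a_k$. If some monomial $S\ni j$ has $L(S)\ne L_j$, then also
$\theta_j\le1/4$, and $\theta_j\le1/5$ when $k\ge4$.
\end{claim}

\begin{proof}
Write $w=2^{-k}$, $p=p_j$ and $g=D_jf$. Apply Proposition~\ref{prop:gain} to $e=j$, with $r=1$ and $H$ the
set of all other variables. It gives $2^{k-1}p\ge5/4$, so $p\ge3w$ by Fact~\ref{fact:kt}. This proves the
first assertion for $k\le4$.

For a monomial $S\ni j$, the set $\cl S$ has at most $k-1$ elements outside $\{j\}\cup L_j$. Sum
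\eqref{eq:nbr} over the elements of $N(\{j\})$ outside $\{j\}\cup L_j$, and use~\eqref{eq:chain} and
Claim~\ref{cl:local}. We get
\begin{equation}\label{eq:single}
\tfrac3{10}+\tfrac65p\le2^{1-d}+w(N(\{j\}))\le3w+(k-1)p.
\end{equation}
For $k\ge6$ this says that $\theta_j\le a_k$.

Let $k=5$ and suppose $p<\frac72w$. By Fact~\ref{fact:kt}, $p=3/32$ and the support of $g$ lies in an
affine subspace of codimension $2$ over $\mathbb F_2$. Each of the three nontrivial parity checks of this
subspace involves at least three variables, because $j$ has no switch. A variable occurs in none or in two
of the checks, so at least five variables occur. Flipping such a variable $i$ moves the support of $g$ off
itself, so
\[
\sum_{S\ni i,j}\hat f(S)^2=\|D_ig\|_2^2=p/2=3/64.
\]
By~\eqref{eq:nbr}, $w(i)\le3/64$. As $w(i)$ is a power of two, $w(i)\le2/64$. We may therefore subtract
$5/64$ from the right side of~\eqref{eq:single}. This gives $33/80\le25/64$, which is false.

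For the second assertion, take $S$ inclusion-maximal. Then $|S|\le k-1$, and Fact~\ref{fact:supp} gives
$p\ge2^{1-|S|}\ge4w$. Let $k\ge4$. If $|S|\le k-2$, then $p\ge8w$. Otherwise $|S|=k-1\ge3$, and we can pick
$t\in S\setminus\{j\}$ with $L(S\setminus\{t\})\ne L_j$. Every monomial containing $S\setminus\{t\}$ has
size at most $k-1$. So the coefficient $\ell$ of $\chi_{S\setminus\{j,t\}}$ in $g$ is a nonconstant affine
function of the other variables, and
\[
\Pr[g\ne0,\ \ell\ne0]\ge2^{3-k}\Pr[\ell\ne0]=8w\Pr[\ell\ne0].
\]
By Fact~\ref{fact:lo}, either $p\ge5w$ or $\{\ell=0\}$ is a hyperplane. In the latter case $g$ does not
vanish identically on it, so $p\ge4w+\frac12\cdot2^{1-k}=5w$.
\end{proof}

\noindent\emph{The weight of the labels.}
A \emph{class} is a set $Q=\{j:L_j=L\}$ of variables, where $L$ is inclusion-maximal among the label sets
of variables. Its level is that of its members. Assign each label to a class of smallest level among those
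whose members carry it. Treat the term $2^{1-d}$ of $W(F)$ as one more label, carried by all variables, and
assign it in the same way. Let $\beta_Q$ be the total weight assigned to $Q$.

Let $Q$ be a class of level $k$ with label set $L$, and write $w=2^{-k}$. By~\eqref{eq:chain},
$\beta_Q\le2w$. Each element of $N(Q)\setminus(Q\cup L)$ has a carrier $i\notin Q$ that shares a monomial
with a member of $Q$, and $L\not\subseteq L_i$ by maximality. So the second case of~\eqref{eq:nbr} applies
to it. For a monomial $S$ meeting $Q$, the set $\cl S$ has at most $k-|S\cap Q|$ such elements. Also
$w(Q)=\sum_S\hat f(S)^2\sum_{j\in S\cap Q}\theta_j$. Claim~\ref{cl:local} and~\eqref{eq:chain} now give
\[
\sum_{S\cap Q\ne\emptyset}\hat f(S)^2\,\Phi_Q(S)\ge\frac3{10}-2w,\qquad\text{where}\quad
\Phi_Q(S)=\sum_{j\in S\cap Q}\theta_j+\frac{k-|S\cap Q|}2-\frac65 .
\]
For $S$ meeting $Q$, put $\rho_Q(S)=\max(\Phi_Q(S),0)/(\frac3{10}-2w)$ if $k\ge3$, and $\rho_Q(S)=4/3$ if
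$k=2$. Put $\rho_Q(S)=0$ for other $S$. Then $\sum_S\hat f(S)^2\rho_Q(S)\ge1$; for $k=2$ this holds because
$\mu(Q)\ge3w=3/4$. Consequently
\[
W(F)\le\sum_S\hat f(S)^2\,c(S),\qquad\text{where}\quad c(S)=\sum_{i\in S}\theta_i+\sum_Q\beta_Q\rho_Q(S).
\]
By Parseval's identity, it remains to show that $c(S)<3/2$ for every nonempty monomial $S$.

For $k\ge3$ let $\kappa_k=2^{1-k}/(\frac3{10}-2^{1-k})$. If $Q$ has level $k$ and $|S\cap Q|=m\ge1$, then
\[
2^{1-k}\rho_Q(S)\le b_k(m):=\kappa_k\max\Bigl(ma_k+\frac{k-m}2-\frac65,\ 0\Bigr)\le b_k(1).
\]
The numbers $b_k(1)$ decrease with $k$. For $k\ge6$ they are less than both $1/5$ and $2a_k$. Put
$c_k(m)=ma_k+(k-m)/5+b_k(m)$. We will use these values:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
k&a_k&\kappa_k&b_k(1)&c_k(1)&c_k(k)\\\hline
3&1/3&5&2/3&7/5&1\\
4&1/3&5/7&19/42&97/70&10/7\\
5&2/7&5/19&2/7&48/35&198/133\\
6&19/81&5/43&<0.18&<1.42&<1.44
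\end{array}
\]
Fix $S$, and let $j\in S$ have the smallest level, $k$. Every class meeting $S$ has level at least $k$.

\medskip\noindent\emph{Case 1: $L(S)=L_j$.}
Let $m$ be the number of $i\in S$ with $L_i=L_j$. Only a class with label set $L_j$ can meet $S$.
\begin{itemize}
\item If $k=2$, then $c(S)\le\frac23+\frac12\cdot\frac43=\frac43$.
\item If $3\le k\le6$, the other variables of $S$ number at most $k-m$ and have level at least $4$. They
have $\theta_i\le1/5$ by Claim~\ref{cl:theta}, so $c(S)\le c_k(m)$. Since $c_k$ is convex,
$c_k(m)\le\max(c_k(1),c_k(k))<3/2$.
\item If $k\ge7$, then $c(S)\le ka_k+b_k(1)<6/5$.
\end{itemize}

\noindent\emph{Case 2: $L(S)\ne L_j$.}
Now $L_i\ne L(S)$ for every $i\in S$, so the second part of Claim~\ref{cl:theta} applies throughout $S$.
The set $\cl S\setminus L_j$ has at most $k$ elements and includes at least two variables and one label.
In particular $k\ge3$.

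We bound $\sum_Q\beta_Q\rho_Q(S)$ label by label. Only the labels of $L(S)$ and the term $2^{1-d}$
contribute. The labels of $L_j$ and the term $2^{1-d}$ weigh at most $2^{1-k}$ in total, and are assigned
to classes of level at most $k$. Such a class has level exactly $k$ if it meets $S$, so together they
contribute at most $b_k(1)$. Any other label weighs no more than a variable of the class it is assigned to,
so it contributes at most $b_k(1)/2$.
\begin{itemize}
\item If $k=3$, then $\cl S\setminus L_j$ consists of one label and two variables, both with
$\theta_i\le1/4$. A class of level $3$ meeting $S$ has $\Phi_Q(S)\le\frac14+1-\frac65=\frac1{20}$, and so
$\rho_Q(S)\le1$. Thus $L_j$ and $2^{1-d}$ contribute at most $1/4$, and
$c(S)\le\frac12+\frac14+\frac13<\frac32$.
\item If $k\ge4$, then
\[
c(S)\le b_k(1)+k\max\Bigl(\min\bigl(a_k,\tfrac15\bigr),\ \tfrac12b_k(1)\Bigr).
\]
This is $19/14$ for $k=4$ and $9/7$ for $k=5$. It is less than $7/5$ for $k=6$ and less than $6/5$ for
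$k\ge7$.
\end{itemize}
So $c(S)<3/2$ in all cases, and the lemma follows. \qed

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

We may assume that $f$ is nonconstant, and we regard it as a labelled function of order $d$ with no labels.
A Boolean function of degree at most $d$ has block sensitivity at most $2d^2$~\cite{NS}. As Nisan and
Smolensky observed (see~\cite{BdW}), a monomial of maximum size contains a sensitive block at every input.
So such a function has at most $2d^2$ pairwise disjoint monomials of maximum size.

We build sets $\emptyset=H_0\subseteq H_1\subseteq\dots\subseteq H_r$ of relevant variables such that
$|S\setminus H_m|\le d-m$ for every monomial $S$. Given $H_m$, take a maximal family $\mathcal T$ of
pairwise disjoint sets of the form $S\setminus H_m$ and of size $d-m$. Add their union to $H_m$ to form
$H_{m+1}$.

Under a random restriction of $H_m$, the coefficient of each $T\in\mathcal T$ is a nonzero polynomial of
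degree at most $m$. By Fact~\ref{fact:supp}, some restriction has at least $2^{-m}|\mathcal T|$ members of
$\mathcal T$ as monomials, and these have maximum size. Hence $|\mathcal T|\le2^{m+1}d^2$, and $H=H_r$ has
size at most $d^32^{r+1}$.

Let $B$ be the number of relevant variables that do not have $r$ independent switches. Apply
Proposition~\ref{prop:gain} to each variable outside $H$, and then Proposition~\ref{prop:upper}
and~\eqref{eq:key}:
\[
\bigl(R(f)-|H|\bigr)+\tfrac14\bigl(B-|H|\bigr)\ \le\ \sum_{i\notin H}\E\gamma_i\ \le\ 2^dW_d-2
\ =\ 3\cdot2^{d-1}-2 .
\]
Thus $B\le4(3\cdot2^{d-1}-2-R(f))+5|H|$, which is the first assertion. Setting $B=R(f)$ gives the
second. \qed

\end{document}
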